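\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}

\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\newcommand\B{{\mathcal B}}
\newcommand\Co{{\mathcal C}}
\newcommand\G{{\mathcal G}}
\newcommand\Or{{\mathcal O}}
\newcommand\U{{\mathcal U}}
\newcommand\XX{{\mathcal X}}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\ve{\varepsilon}
\newcommand\vf{\varphi}
\newcommand\de{d^\flat}
\newcommand\supp{\operatorname{supp}}
\newcommand\Id{\operatorname{Id}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Fix{\operatorname{Fix}}
\newcommand\Prs{\operatorname{Pr}}

\begin{document}

\title[Determinants of almost every Anosov diffeomorphism]{Dynamical determinants of almost every Anosov diffeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

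\begin{abstract}
We find the domain of holomorphy of the dynamical determinant of almost every
$\Co^{r+1}$ Anosov diffeomorphism with a $\Co^r$ weight, in all dimensions and
for all $r>0$. It is the disk of Kitaev and Baladi--Tsujii, enlarged by
dividing the entropy by two in their variational formula. The zeros in this
disk are the inverse eigenvalues of the transfer operator. For transitive maps
and nowhere vanishing weights, its circumference is almost surely a natural
boundary.
\end{abstract}
\maketitle

\section{Introduction}

We ask how far the dynamical Fredholm determinant of a typical hyperbolic
system of finite smoothness can be continued, and whether its zeros keep their
spectral meaning all the way. Background on the subject can be found in
\cite{Ba}. Our main point is that the errors caused by finite smoothness, which
are usually added in absolute value, almost always cancel like independent
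random variables. We begin with an informal computation.

Let $X$ be a compact connected manifold of dimension $d$, let $r>0$, and let
$T:X\to X$ be a $\Co^{r+1}$ Anosov diffeomorphism. Thus $TX=E^u\oplus E^s$,
where $\|DT^n|_{E^s}\|$ and $\|DT^{-n}|_{E^u}\|$ are $\Or(\lambda^n)$ for some
$\lambda<1$. For $g\in\Co^r(X,\C)$ put $T_gu=g\cdot u\circ T$,
$g_n=\prod_{t<n}g\circ T^t$, and
\[
\de_{T,g}(z)=\exp\Big[-\sum_{n\ge1}\frac{z^n}{n}\Tr^\flat T_g^n\Big],\qquad
\Tr^\flat T_g^n=\sum_{x\in\Fix T^n}\frac{g_n(x)}{|\det(\Id-DT^n(x))|}.
\]
Let $\Delta_n=|\det DT^n|_{E^u}|$ and $\Phi=\log(|g|/\Delta_1)$. For an ergodic
measure $\mu$, let $h_\mu$ be the entropy, and let $-\chi^s_\mu<0<\chi^u_\mu$ be
the Lyapunov exponents nearest to zero.

About $e^{nh_\mu}$ points of period $n$ are distributed like $\mu$. Each enters
the trace with a weight of size $e^{n\int\Phi d\mu}$. After the resonances are
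subtracted, what remains of this weight is smaller by a factor $\delta^r$,
where $\delta$ is the precision with which an itinerary of length $n$ locates a
point. If the remainders add up, their number $e^{nh_\mu}$ appears in the error.
If their signs are independent, only $e^{nh_\mu/2}$ does. The two possibilities
lead to the cases $\theta=1$ and $\theta=1/2$ of
\begin{equation}\label{eq:Q}
Q_\theta(T,g)=\inf_{\substack{p,q>0\\p+q<r}}\exp\,\sup_{\mu\text{ ergodic}}
\Big\{\theta h_\mu+\int\Phi\,d\mu-\min\{p\chi^s_\mu,\,q\chi^u_\mu\}\Big\}.
\end{equation}

We understand ``almost every'' in the spirit of prevalence \cite{HSY,KH}: a
statement has to hold for almost every perturbation of \emph{every} system.
Embed $X$ smoothly in $\R^D$ and let $\pi$ be the nearest point projection onto
$X$. Fix a smooth $\beta:\R^D\to[0,1]$, equal to $1$ on $[-1,1]^D$ and supported
in $(-2,2)^D$. Put $\beta_{j,a}(x)=\beta(2^jx-a)$ for $a\in\Z^D$. Fix any
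$\nu\ge r+3$ and define
\begin{align*}
T_\omega(x)&=\pi\Big(Tx+\sum_{j\ge j_0}\sum_a2^{-\nu j}\beta_{j,a}(x)
\big(v_{j,a}+\Xi_{j,a}(2^jx-a)\big)\Big),\\
g^\iota&=g+\sum_{j\ge j_0}\sum_a j^{-2}2^{-rj}\iota_{j,a}\beta_{j,a}.
\end{align*}
Here $\omega_{j,a}=(v_{j,a},\Xi_{j,a})\in\R^D\times\R^{D\times D}$. The scalar
coordinates of $\omega$ have a common $\Co^\infty$ density supported in
$[-1,1]$, the $\iota_{j,a}$ are uniform signs, and all these variables are
independent. We take $j_0$ so large that every $T_\omega$ is Anosov and
conjugate to $T$, and that $g^\iota$ has no zeros if $g$ has none. Note that
$g^\iota\in\Co^r$, that the perturbation of $T$ is as small and as smooth as we
wish, and that $T_\omega$ is chosen once and then iterated. We prove the
following.

\begin{thmm}\label{th:1}
For every $T$ and $g$ as above and almost every $\omega$, the function
$\de_{T_\omega,g}$ is holomorphic in $\{|z|<Q_{1/2}(T_\omega,g)^{-1}\}$.
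Moreover, for each $\rho>Q_{1/2}(T_\omega,g)$ there is a Banach space $\B$ of
distributions, containing $\Co^\infty(X)$ densely, on which $(T_\omega)_g$ is
bounded with essential spectral radius at most $\rho$. The zeros of
$\de_{T_\omega,g}$ in $\{|z|<\rho^{-1}\}$ are, with multiplicity, the inverses
of the eigenvalues on $\B$ of modulus greater than $\rho$.
\end{thmm}

\begin{thmm}\label{th:2}
Suppose also that $T$ is transitive and that $g$ has no zeros. Then for almost
every $(\omega,\iota)$ the circle $|z|=Q_{1/2}(T_\omega,g^\iota)^{-1}$ is the
natural boundary of $\de_{T_\omega,g^\iota}$.
\end{thmm}

Ruelle's inequality $h_\mu\le\int\log\Delta_1\,d\mu$ gives
\[
Q_{1/2}(T,g)\le\|g\|_{L^\infty}\,\lambda^{(r+\dim E^u)/2}.
\]
Liverani and Tsujii \cite{LT}, following \cite{Li} and using the spaces of
\cite{GL,BT}, obtained the extension and its spectral interpretation with an
exponent close to $r/4$. Kitaev \cite{Ki} reached the exponent $r/2$, and more
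precisely the radius $Q_1^{-1}$. Baladi and Tsujii \cite{BT2} proved the
variational expression \eqref{eq:Q} for Kitaev's radius and interpreted the
zeros in his disk. To our knowledge theirs is the best published result. We
always have $Q_{1/2}\le Q_1$. On surfaces the inequality is strict whenever $g$
has no zeros, because equilibrium states of H\"older potentials have positive
entropy. Near a toral automorphism of any dimension, with $g=1$, the ratio of
the two radii is close to $e^{h_{\rm top}/2}$, however small $r$ is.

The earlier results hold for every map. The exceptional null set in Theorem
\ref{th:1} is the cost of the larger disk, and it cannot be removed (Remark
\ref{rem:last}). Particular finitely smooth systems whose determinant is not
entire were constructed in \cite{Je}. The heuristic above is a form of Berry's
diagonal approximation \cite{Be}. For partially expanding maps the same
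approximation suggests a spectral gap given by half a pressure \cite{FW}, and
Gossart \cite{Go} studied it for flat traces with a random roof function. The
idea of perturbing separately the non-recurrent points of an orbit is central
in \cite{KH}.

\section{Basic definitions}

We write $Q=Q_{1/2}$, $L=T_g$ and $\alpha=\min\{r,1\}/2$, and $\Prs$ denotes
topological pressure. We use the standard theory of Anosov maps freely
\cite{KaH}. In particular, uniformly in a $\Co^1$ neighbourhood of $T$ and after
increasing $\lambda<1$, two $e$-pseudo-orbits that stay close enough for
$0\le t\le n$ satisfy
\begin{equation}\label{eq:hyp}
|x_t-x'_t|\le C\big(e+\lambda^t|x_0-x_0'|+\lambda^{n-t}|x_n-x_n'|\big).
\end{equation}
So a perturbation of $\Co^0$ size $e$ moves the continuation of any orbit by
$\Or(e)$.

Given $p,q$, put $\Lambda_m=\max\{\|DT^m|_{E^s}\|^p,\|(DT^m|_{E^u})^{-1}\|^q\}$.
This sequence is submultiplicative. For $m_0\ge1$ consider the continuous
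function
\begin{equation}\label{eq:f}
f=\log(|g|+m_0^{-1})-\log\Delta_1+m_0^{-1}\log\Lambda_{m_0}.
\end{equation}

\begin{lem}\label{lem:pressure}
We have $2\log Q=\inf\Prs(2f)$, the infimum being over $m_0\ge1$ and $p,q>0$
with $p+q<r$. In particular $Q$ is upper semicontinuous in $(T,g)$.
\end{lem}
\begin{proof}
Fix $p,q$. The functions $\mu\mapsto h_\mu+2\int f\,d\mu$ are upper
semicontinuous on the compact set of invariant measures. Along $m_0=2^k$ they
decrease to their infimum over all $m_0$. Hence their maxima $\Prs(2f)$ decrease
to the maximum of the limit. By the subadditive ergodic theorem and the ergodic
decomposition, this maximum is twice the supremum in \eqref{eq:Q}. Each
$\Prs(2f)$ is continuous in $(T,g)$ by structural stability.
\end{proof}

Using an adapted metric, choose $\varkappa>1$ and a finite smooth atlas
$\Psi_i:U_i\to\R^{\dim E^u}\times\R^{\dim E^s}$ in which $DT$ is very close to a
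block diagonal matrix whose blocks expand and contract by at least
$\varkappa^2$. Let $\{\zeta_i\}$ be a subordinate smooth partition of unity.
Given $N$, take $\vf\in\Co^\infty(\R^d)$ supported very near $0$, with integral
$1$ and with vanishing moments of orders $1,\dots,N$. Put
$\vf_s(x)=e^{ds}\vf(e^sx)$ and
\[
J_su=\sum_i\big[\vf_s*((\zeta_iu)\circ\Psi_i^{-1})\big]\circ\Psi_i\quad(s>0),
\qquad J_0=0,\qquad \Pi_s=\Id-J_s .
\]
These operators are uniformly bounded on $\Co^0$ and on $\Co^\alpha$, and their
kernels are supported in $|x-y|\le e^{-s}$. By Taylor's formula,
\begin{equation}\label{eq:moll}
\|\Pi_su\|_{\Co^0}\le Ce^{-\alpha s}\|u\|_{\Co^\alpha},\qquad
\|\Pi_s^*u\|_{\Co^0}\le Ce^{-Ns}\|u\|_{\Co^N}.
\end{equation}
Writing $\Id=\sum\zeta_i$ splits $\Pi_s$ into one term for each chart, and each
term has the same properties.

\begin{lem}\label{lem:flat}
$\Tr(J_{n^2}L^n)=\Tr^\flat L^n+\Or(C^ne^{-\alpha n^2})$.
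\end{lem}
\begin{proof}
Put $s=n^2$. In charts the left side is
$\sum_i\int\vf_s(T^ny-y)\,\zeta_i(y)g_n(y)\,dy$. By the closing lemma, the
integrand is supported within $Ce^{-s}$ of $\Fix T^n$, a set of at most $C^n$
points. Near each of them take $T^ny-y$ as the variable of integration. The
Jacobian is bounded below, and both it and $\zeta_ig_n$ vary by at most
$C^ne^{-\alpha s}$ there.
\end{proof}

Finally we define truncated iterates, in which a function is removed as soon as
its frequency at time $n$ drops below $e^{\ve n}$. Given $\ve>0$ and an integer
$M$, let $P_n=J_{\ve n}$ if $M$ divides $n$, and $P_n=0$ otherwise. Put
\[
R_0=\Id,\qquad R_{n+1}=L(\Id-P_n)R_n,\qquad B_n=P_nR_n.
\]
Then $R_1=L$ and
\begin{equation}\label{eq:renewal}
LR_n=R_{n+1}+LB_n,\qquad L^n=R_n+\sum_{m<n}L^{n-m}B_m .
\end{equation}

\section{The Banach spaces of distributions}

Our spaces are built from the operator itself, in the manner of a renewal tower
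(compare \cite{Yo}). The construction needs only two properties of the $R_n$,
which we now list. Fix an integer $k_0>r+d$, and let $H_+\subset H\subset H'$ be
the $L^2$ Sobolev spaces of orders $2k_0$, $k_0$, $-k_0$. The inclusion
$H_+\subset H$ is trace class, and $\|J_s\|_{H'\to H_+}\le Ce^{3k_0s}$. Let
$\mathcal I$ consist of $(0,0)$ and the pairs of integers $(k,i)$ with $k\ge1$,
$i\ge0$. Given $\rho>0$, put $\rho_1=\rho e^{-3k_0\ve}$ and assume:
\begin{itemize}
\item[{\bf (P1)}] For all $(k,i),(k',i')\in\mathcal I$ and $m,n\ge0$,
\[
\|L^{k'}\Pi_{i'}R_mR_n\Pi_iL^k\|_{H\to H'}\le
\frac{C_{k,k'}\,\rho_1^{m+n}}{(1+i)(1+i')}.
\]
\item[{\bf (P2)}] $\Tr(J_{n^2}R_n)=\Or(\rho^n)$.
\end{itemize}
There is no randomness in this section.

\begin{lem}\label{lem:space}
There is a Banach space $\B$, with continuous inclusions
$H\subset\B\subset H'$ and with $\Co^\infty(X)$ dense, on which $L$ is bounded
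with essential spectral radius at most $\rho$. Moreover
$\|R_n\|_{H\to\B}\le\rho^n$ and $\|B_m\|_{\B\to H_+}\le C\rho^m$.
\end{lem}
\begin{proof}
Choose $e_k>0$ with $e_0=1$ and $\sup_ke_kC_{k,k'}<\infty$ for each $k'$. Let $S$
run over the operators $e_k(1+i)\Pi_iL^k$, $(k,i)\in\mathcal I$. Let
$\widehat\B$ be the space of families $\hat u=(u_{n,S})_{n\ge0}$ in $H$ with
$\|\hat u\|=\sum\rho^n\|u_{n,S}\|_H<\infty$. By ({\bf P1}),
$\Sigma\hat u=\sum R_nSu_{n,S}$ defines a bounded map $\widehat\B\to H'$. Let
$\B$ be its image with the quotient norm. The bound on $R_n$ is then clear. The
image of the finite families is $\sum_kL^kH$, and
$\|L^ku-J_iL^ku\|_\B\le\|u\|_H/(e_k(1+i))$ for $k\ge1$. Hence $\Co^\infty$ is
dense in $\B$.

Let $\widehat L$ move each entry from $(n,S)$ to $(n+1,S)$, and add
$\sum B_nSu_{n,S}$ to the entry $(1,\Id)$. The first operation has norm $\rho$.
The second is compact, because ({\bf P1}) gives
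\begin{equation}\label{eq:B}
\|B_mR_nS\|_{H\to H_+}\le C\rho^{m+n}.
\end{equation}
By \eqref{eq:renewal}, $\Sigma\widehat L=L\Sigma$ on finite families. For these,
and by continuity for all families, ({\bf P1}) yields
\[
\|\Sigma\widehat L\hat u-LJ_i\Sigma\hat u\|_{H'}\le C\|\hat u\|/(1+i).
\]
So $\widehat L$ preserves $\ker\Sigma$ and induces a bounded extension of $L$ to
$\B$. Up to a relatively compact set, this extension maps the unit ball into the
ball of radius $\rho$. Its essential spectral radius is therefore at most $\rho$
\cite{Nu}. Finally $B_m$ is a polynomial in $L$ and the $P_n$, so it extends to
$\B$, and \eqref{eq:B} bounds its norm.
\end{proof}

\begin{lem}\label{lem:det}
The function $\de_{T,g}$ is holomorphic in $\{|z|<\rho^{-1}\}$. Its zeros there
are, with multiplicity, the inverses of the eigenvalues of $L:\B\to\B$ of modulus
greater than $\rho$.
\end{lem}
\begin{proof}
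Take $\rho'>\rho$ such that no eigenvalue has modulus $\rho'$. Let $E$ be the
spectral projector for $\{|z|>\rho'\}$, and $L_E$ the restriction of $L$ to its
range. By \eqref{eq:renewal}, $E=L_E^{-n}ER_n+\sum_{m<n}L_E^{-m}EB_m$. The first
term tends to zero on $H$. By density, $E=\sum_{m\ge0}L_E^{-m}EB_m$ on $\B$.
Multiply by $L_E^n$ and take traces. The terms with $m\ge n$ sum to
$\Or(\rho^n)$, so
\[
\Tr L_E^n=\sum_{m<n}\Tr(B_mL^{n-m}E)+\Or(\rho^n)
=\sum_{m<n}\Tr(B_mL^{n-m})+\Or(n\rho'^{\,n}).
\]
The traces in the sums are taken on $H$, and we used Lemma \ref{lem:space} and
the trace class inclusion $H_+\subset H$.

On the other hand, $\|B_m\|_{\Co^0\to H_+}\le C^{m+1}$. So \eqref{eq:renewal}
and \eqref{eq:moll} give
\[
\Tr(J_{n^2}L^n)=\Tr(J_{n^2}R_n)+\sum_{m<n}\Tr(B_mL^{n-m})+\Or(C^ne^{-\alpha n^2}).
\]
By ({\bf P2}) and Lemma \ref{lem:flat},
$\Tr^\flat L^n=\Tr L_E^n+\Or(n\rho'^{\,n})$. Thus $\de_{T,g}(z)/\det(\Id-zL_E)$
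is holomorphic and nonzero for $|z|<1/\rho'$.
\end{proof}

\section{The proof of Theorem \ref{th:1}}

Fix $\omega_0$, write $T_0=T_{\omega_0}$, and let $\rho>Q(T_0,g)$. We shall find
a neighbourhood $\U$ of $\omega_0$, restricting only finitely many coordinates,
in which ({\bf P1}) and ({\bf P2}) hold almost surely for $L=(T_\omega)_g$. This
proves the theorem, since for each rational $\rho$ the set
$\{Q(T_\omega,g)<\rho\}$ is covered by countably many such neighbourhoods.

By Lemma \ref{lem:pressure}, choose $p,q,f$ for $T_0$ with $\Prs(2f)<2\log\rho$.
We use an atlas adapted to $T_0$. A \emph{chain of length $n$} is a product
\[
A=L^{n_1}\Pi_{s_1}L^{n_2}\cdots\Pi_{s_{k-1}}L^{n_k},\qquad
1\le n_l\le M,\quad\sum n_l=n,\quad s_l\ge0,
\]
with the following two properties, where we put $s_0=s_k=0$:
\begin{itemize}
\item all but $\sqrt n$ indices $l$ satisfy $n_l=M$ and $s_l\ge n^{1/3}$;
\item all but $3\ve n/M$ indices $l$ satisfy $s_l\ge\ve^2n$.
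\end{itemize}

\begin{lem}\label{lem:key}
There is $C_0=C_0(T_0,g,f)$ such that for each small $\ve$ one can choose $N$,
$M$, $\U$ with
\[
\int_\U|\Tr(KA)|^2\,d\mathbb P(\omega)\le e^{(\Prs(2f)+C_0\ve)n}
\]
for all chains $A$ of large length $n$. Here $K$ is either $J_{n^2}$ or an
operator $u\mapsto u_1\int u_2u$ with $\|u_1\|_{\Co^r},\|u_2\|_{\Co^r}\le1$.
\end{lem}

Let us first deduce ({\bf P1}) and ({\bf P2}). Take $\ve$ so small that
$\Prs(2f)+C_0\ve<2\log\rho_1$. Then ({\bf P2}) follows from the Borel--Cantelli
lemma. For fixed $k,k'$ and large $m+n$, the products in ({\bf P1}) are chains.
Since $k_0>r+d$, there is an orthonormal basis $(u_a)$ of $H$ with
$\sum\|u_a\|^2_{\Co^r}<\infty$, and
$\|A\|_{H\to H'}^2\le\sum_{a,b}|\int u_aAu_b|^2$. So Borel--Cantelli gives
({\bf P1}) for $i,i'\le(m+n)^2$. For the other $i,i'$ it follows from the bound
$C_{k,k'}C^{m+n}e^{-\alpha\max\{i,i'\}}$ supplied by \eqref{eq:moll}.

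The rest of the section proves Lemma \ref{lem:key}. After $\ve$ we choose, in
this order, a small $\delta$, then $N$, $M$, $\U$, and finally $n$. Constants $C$
may depend on $\delta$ and $N$ but not on $M$, while $C_M$ may also depend on $M$.
Since $k\le n/M+\sqrt n$, we may assume that each factor $C^kC_M^{\sqrt n}$ below
is at most $e^{\ve n}$.

\subsection{Itineraries}
For $m\le M$ let $E_m$ be a maximal $\delta$-separated set for the distance
$\max_{0\le t\le m}|T_0^tx-T_0^ty|$. Let $\{\vartheta_y\}_{y\in E_m}$ be a smooth
partition of unity subordinate to the balls of radius $2\delta$ for this
distance, and let $V_y$ be the ball of radius $3\delta$. Write $f_m$ for the
Birkhoff sum of $f$ under $T_0$. For large $M$,
\begin{equation}\label{eq:sums}
\sum_{y\in E_M}e^{2f_M(y)}\le e^{(\Prs(2f)+\ve)M},\qquad
\#E_M\le e^{(h_{\rm top}+1)M}.
\end{equation}
By submultiplicativity, $\log\Lambda_m$ exceeds the Birkhoff sum of
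$m_0^{-1}\log\Lambda_{m_0}$ by at most a constant. Hence, for small $\delta$ and
$\U$, the maps $T_\omega$ with $\omega\in\U$ satisfy
\begin{equation}\label{eq:dist}
\sup_{V_y}|g_m|\,\sup_{V_y}\Lambda_m\,\sup_{V_y}\Delta_m^{-1}\le
Ce^{f_m(y)+\ve m}\qquad(y\in E_m,\ m\le M).
\end{equation}

Split $K$ and each $\Pi_{s_l}$ according to the charts, and split $L^{n_l}$ as
$\sum_y\vartheta_yL^{n_l}$. This gives $\Tr(KA)=\sum_w\tau_w$, where the
\emph{itinerary} $w$ consists of charts $i_0,\dots,i_k$ and points
$y_l\in E_{n_l}$. (If $K=J_{n^2}$, then $i_0=i_k$.) In coordinates,
\[
\tau_w=\Tr(\mathcal K\mathcal L_1\mathcal P_1\cdots\mathcal P_{k-1}\mathcal L_k),
\qquad \mathcal L_lu=G_l\cdot u\circ F_l .
\]
Here $F_l$ is $T_\omega^{n_l}$ on $V_l=V_{y_l}$, read in the charts $i_{l-1}$ and
$i_l$, and $G_l=\zeta_{i_{l-1}}\vartheta_{y_l}g_{n_l}$. Also
$\mathcal P_lu=u-\vf_{s_l}*u$, or $\mathcal P_l=\Id$ if $s_l=0$. The operator
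$\mathcal K$ is convolution with $\vf_{n^2}$ or has rank one.\footnote{If $V_l$
or its image does not fit in the relevant chart, the term vanishes and we discard
the itinerary.}

Put $t_l=n_1+\dots+n_l$, and call $[t_{l-1},t_l)$ the $l$-th \emph{block}. Then
$\tau_w$ is an integral over the \emph{paths} of $w$. These are the sequences
$x_0,\dots,x_{n-1}$ with $x_{t_{l-1}}\in\supp\vartheta_{y_l}$ which are orbits of
$T_\omega$ inside each block and jump by at most $e^{-s_l}$ at time $t_l$. In the
$l$-th block a path stays within $3\delta$ of the $T_0$-orbit of $y_l$.

\subsection{A single itinerary}
We claim that for all $\omega\in\U$,
\begin{equation}\label{eq:single}
|\tau_w|\le e^{3\ve n}\prod_le^{f_{n_l}(y_l)}.
\end{equation}
This is a Kitaev type estimate, and we prove it with the cone decomposition of
\cite{BT,BT2}.

Take a smooth dyadic decomposition $\sum_\gamma\psi_\gamma^3=1$ of frequency
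space. For $\gamma=0$, to which we give the level $\ell=0$, the support is in
$|\xi|\le2$. For $\gamma=(\ell,u)$ or $(\ell,s)$ with $\ell\ge1$, it lies in
$2^{\ell-1}\le|\xi|\le2^{\ell+1}$ and in the cone $|\xi_s|\le\varkappa|\xi_u|$,
respectively $|\xi_u|\le\varkappa|\xi_s|$. Let $b_\gamma$ be the probability
density proportional to $(1+2^\ell|x|)^{-d-1}$. Call $(\gamma,\gamma')$
\emph{linked} if ${}^tDF_l(x)\supp\psi_{\gamma'}$ meets $\supp\psi_\gamma$ for
some $x\in V_l$. The kernel of $\psi_\gamma(D)\mathcal L_l\psi_{\gamma'}(D)$
satisfies
\begin{multline}\label{eq:kernel}
\Big|\int\check\psi_\gamma(x-x')G_l(x')\check\psi_{\gamma'}(F_lx'-y)\,dx'\Big|\\
\le\Gamma_l(\gamma,\gamma')\int_{V_l}b_\gamma(x-x')\,b_{\gamma'}(F_lx'-y)\,dx',
\end{multline}
where $\Gamma_l=C\sup|G_l|$ for linked pairs and
$\Gamma_l=C_M2^{-r\max\{\ell,\ell'\}}$ for the others.

Only the second case needs proof. The change of variable $x'\mapsto F_lx'$, whose
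Jacobian is $\Co^r$, allows us to assume $\ell\ge\ell'$. If $x$ is outside a fixed
small neighbourhood of $\supp\vartheta_{y_l}$, the decay of $\check\psi_\gamma$
suffices. Otherwise put $x'=x+h$ and extend $F_l$ to a $\Co^{r+1}$ map of $\R^d$.
Expand $\check\psi_{\gamma'}$ to order $\lfloor r\rfloor$ in the nonlinear part
$F_l(x+h)-F_lx-DF_l(x)h$. Then replace this nonlinear part and $G_l$ by their
Taylor polynomials. Each resulting term is a polynomial in $h$ times a derivative
of $\check\psi_{\gamma'}$ at $F_lx-y+DF_l(x)h$. Its Fourier transform in $h$ is
supported in ${}^tDF_l(x)\supp\psi_{\gamma'}$, so it contributes nothing. The
remainder is at most $C_M2^{-r\ell}(1+2^\ell|h|)^Cb_{\gamma'}(F_lx-y)$, and
\eqref{eq:kernel} follows.

Put $\mathsf m(0)=1$, $\mathsf m(\ell,s)=2^{p\ell}$ and
$\mathsf m(\ell,u)=2^{-q\ell}$. By the choice of charts, $((\ell,s),(\ell',u))$
is never linked. A linked pair of type $(s,s)$ has
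$2^{\ell-\ell'}\le C\sup\|DT_\omega^{n_l}|_{E^s}\|$. One of type $(u,u)$ has
$2^{\ell'-\ell}\le C\sup\|(DT_\omega^{n_l}|_{E^u})^{-1}\|$. For type $(u,s)$ the
ratio of weights is $2^{-q\ell-p\ell'}$. A linked pair containing $0$ has
$\ell,\ell'\le C_M$. Since $p+q<r$, we get for some $c>0$
\[
\sum_{\gamma'}\Gamma_l(\gamma,\gamma')\frac{\mathsf m(\gamma)}{\mathsf m(\gamma')}
\le C\sup_{V_l}|g_{n_l}|\sup_{V_l}\Lambda_{n_l}+C_M2^{-c\ell}.
\]
Moreover
$\|\mathcal P_{l-1}\check\psi_\gamma\|_{L^1}\le C\min\{1,2^\ell e^{-s_{l-1}}\}$.
Multiplied by this factor, the last sum is at most
\begin{equation}\label{eq:row}
C\sup_{V_l}|g_{n_l}|\sup_{V_l}\Lambda_{n_l}+C_Me^{-cs_{l-1}},
\end{equation}
uniformly in $\gamma$.

Now insert $\sum\psi_\gamma(D)^3$ at each junction of $\tau_w$, giving one factor
to each neighbouring $\mathcal L_l$ and one to $\mathcal P_l$ or $\mathcal K$. By
\eqref{eq:kernel}, apart from the scalar factors just estimated, each term is
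dominated by an average of operators $u\mapsto 1_Y\cdot u\circ F$. Here $F$ is
the composition of the $F_l$ with translations in between, and $Y$ is its domain.

Two points of $Y$ stay close at all times. So the cone conditions apply to their
difference, and show that $F-\Id$ is injective on $Y$. They also give
\[
|\det(DF-\Id)|^{-1}\le\Delta^*:=C^k\prod_l\sup_{V_l}\Delta_{n_l}^{-1}.
\]
Therefore $\int_Y|b(Fx-x)|\,dx\le\Delta^*\|b\|_{L^1}$ for every $b$. In
particular $Y$ has volume at most $C\Delta^*$.

It remains to sum over the frequencies at the ends. If $K=J_{n^2}$, use
$\sum_\gamma\|\vf_{n^2}*\check\psi_\gamma\|_{L^1}\le Cn^2$. If $K$ has rank one,
use $\|\psi_\gamma(D)u\|_{\Co^0}\le C2^{-r\ell}\|u\|_{\Co^r}$. In both cases
$|\tau_w|$ is at most $Cn^2\Delta^*$ times the product of the numbers
\eqref{eq:row}. The second term of \eqref{eq:row} is negligible for all but
$\sqrt n+1$ indices. So \eqref{eq:dist} gives \eqref{eq:single}.

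\subsection{Averaging}
Let $j=\lfloor n^{1/10}\rfloor$, $\eta=2^{-j}$ and $\sigma=\eta^\nu$. Condition on
all variables except $v=(v_{j,a})_a$, which $\U$ does not restrict. For each
itinerary that has a path for some $v$, fix one such path. Call a time
\emph{wild} if it is within $n^{1/5}$ of some $t_l$, $0\le l\le k$, with
$s_l<n^{1/3}$, and \emph{tame} otherwise. There are at most $3n^{7/10}$ wild
times. By \eqref{eq:hyp}, at a tame time every path of $w$, for every $v$, is
within $o(\eta)$ of the fixed one.

We expand $|\Tr(KA)|^2=\sum\tau_w\overline{\tau_{w'}}$. For a pair $(w,w')$, list
the two fixed paths one after the other as $x_0,\dots,x_{2n-1}$. Group the $2k$
blocks into \emph{windows} of $b=\lfloor n^{1/20}\rfloor$ consecutive blocks; the
last window may be shorter. If a window has no wild time and contains a block
with $s_l\ge\ve^2n$, \emph{mark} the last time of the first such block. The
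unmarked windows have total length at most $6\ve n+o(n)$. A mark $t$ is
\emph{isolated} if $|x_t-x_{t'}|>10D\eta$ for every tame $t'\ne t$.

Suppose that $(w,w')$ has more than $6n^{7/10}$ isolated marks. For each of them
take $a\in\Z^D$ nearest to $2^jx_t$. The supports of these $\beta_{j,a}$ are
disjoint. All paths have $\beta_{j,a}=1$ at time $t$, and $\beta_{j,a}=0$ at the
other tame times. At each wild time insert the partition of $X$ into these
supports and the remainder. This splits $\tau_w\overline{\tau_{w'}}$ into
$e^{o(n)}$ terms. In each term some $\supp\beta_{j,a}$ is visited at no wild time.
The variable $v_{j,a}$ then occurs only in the step from the corresponding mark
$t$ to $t+1$.

If $\beta_{j,a}(x)=1$ and only $v_{j,a}$ varies, then $T_\omega x$ has a density on
$X$ with $\Co^N$ norm at most $C\sigma^{-N-D}$. The step in question is followed by
a chart component of $\Pi_{s_l}$, with $s_l\ge\ve^2n$. By \eqref{eq:moll}, the
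average of these two factors over $v_{j,a}$ has a kernel bounded by
$C\sigma^{-N-D}e^{-N\ve^2n}$. We bound all other factors, including $K$, by their
norms on bounded functions. This gives
\[
|\mathbb E_v\,\tau_w\overline{\tau_{w'}}|\le C_1^ne^{-N\ve^2n},
\]
where $C_1$ depends only on $T_0$ and $g$. By \eqref{eq:sums} we may also assume
that there are at most $C_1^n$ pairs. We fix $N$ with
$C_1^2e^{-N\ve^2}\le e^{\Prs(2f)}$. The pairs just considered then contribute at
most $e^{n\Prs(2f)}$.

\subsection{Counting the other pairs}
For each remaining pair and each non-isolated mark $t$, choose a tame
\emph{partner} $t'\ne t$ with $|x_t-x_{t'}|\le10D\eta$. There are $e^{o(n)}$
possible lists of non-isolated marks and partners, so we may fix the list. Let
$I_-$ be the union of the windows with $t'<t$, let $I_+$ be the union of those with
$t'>t$, and let $I_0$ be the rest. Then $|I_0|\le7\ve n$. For $|i|\le bM$,
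\[
|x_{t+i}-x_{t'+i}|\le C^{bM}\eta\le\delta/(2n).
\]

Follow partners backwards until leaving $I_-$. This shows that every $x_t$ is within
$\delta$ of a point $x_{t^*}$, where $t^*\notin I_-$ depends only on $t$ and the
list. So the $y_l$ of the blocks outside $I_-$ determine the whole sequence up to
$4\delta$. By \eqref{eq:hyp} and the separation of $E_{n_l}$, this leaves at most
$C$ choices for each of the other $y_l$. The same holds with $I_+$ in place of
$I_-$.

Let $W_\pm$ be the product of $e^{f_{n_l}(y_l)}$ over the blocks in $I_\pm$. By the
last paragraph and \eqref{eq:sums},
\[
\sum_{(w,w')}W_\pm^2\le e^{\Prs(2f)|I_\pm|+C_2\ve n},\qquad C_2=C_2(T_0,f).
\]
By \eqref{eq:single} and the Cauchy--Schwarz inequality,
\[
\sum_{(w,w')}|\tau_w\tau_{w'}|\le e^{(6+7\|f\|_{\Co^0})\ve n}
\Big(\sum W_+^2\sum W_-^2\Big)^{1/2}.
\]
Since $|I_+|+|I_-|=2n-|I_0|$, this proves Lemma \ref{lem:key}, and with it
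Theorem~\ref{th:1}.\qed

\section{The proof of Theorem \ref{th:2}}

We shall detect many individual periodic orbits in the Taylor coefficients of the
determinant. These orbits must have no close returns, so we first reduce to
measures of positive entropy.

\begin{lem}\label{lem:entropy}
For almost every $\omega$, the map $T_\omega$ has the following property. For every
H\"older function $\Phi$ and every $q>0$, the supremum of
$\frac12h_\mu+\int\Phi\,d\mu-q\chi^u_\mu$ over ergodic measures is unchanged if we
require $h_\mu>0$. The same holds with $\chi^s_\mu$.
\end{lem}
\begin{proof}
We treat $\chi^u$; the other case follows by reversing time in the argument. Fix a
periodic orbit $O$ and a point $y\notin O$ homoclinic to it, both continued to all
$T_\omega$. Let $\chi$ be the least positive exponent of $O$, and $\Omega$ the
closure of the orbit of $y$. Over $\Omega$, let $E^-$ consist of the vectors whose
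forward iterates grow at exponential rate at most $\chi$. Let $E^+$ consist of those
whose backward iterates decay at a rate greater than $\chi$. These spaces have
complementary dimensions. We claim that almost surely they are transverse.

Given $\omega$, take $j$ large and $a$ nearest to $2^jy$, and vary only
$\omega_{j,a}=(v,\Xi)$. Then $\beta_{j,a}$ remains equal to $1$ near $y$ and to $0$
near the rest of $\Omega$. So $y$ moves in a fixed unstable disk $W^u$, and
$T_\omega y$ in a fixed stable disk $W^s$. The spaces $E^+(y)$ and $E^-(T_\omega y)$
depend only on these two points. Let $y^*\in\pi^{-1}W^s$ be the image of $y$ before
the projection $\pi$ is applied. Then $(v,\Xi)$ is a $\Co^1$ function of
$(y,y^*,\Xi)$, and the two sets of variables have the same dimension. For fixed
$(y,y^*)$, the differential $DT_\omega(y)$ is a surjective affine function of $\Xi$,
so transversality fails only for a null set of $\Xi$. It thus fails only for a null
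set of $(v,\Xi)$. Every bad $\omega$ therefore lies on a null slice of the bad set
in one of countably many directions $(j,a)$. Fubini's theorem proves the claim.

When it is transverse, the splitting $E^-\oplus E^+$ is continuous on $\Omega$. It
is dominated, because the only invariant measure on $\Omega$ sits on $O$. Hence it
extends continuously to the maximal invariant set of a neighbourhood of $\Omega$.
Every such neighbourhood contains a horseshoe, and so carries an ergodic $\mu$ with
$h_\mu>0$. As the neighbourhood shrinks, $\mu$ tends to the measure on $O$. Since
$\dim E^->\dim E^s$, the number $\chi^u_\mu$ is at most the top exponent on $E^-$.
By upper semicontinuity this is at most $\chi+o(1)$.

Thus almost surely no periodic measure exceeds the restricted supremum. Kalinin
\cite[Theorem 1.4 and the remarks after it]{Ka} proved that, for a H\"older linear
cocycle over an Anosov map, the exponents of any ergodic measure are limits of
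exponents of periodic orbits. Apply this to $e^{-\Phi/q}DT_\omega|_{E^u}$, whose
least exponent is $\chi^u_\mu-q^{-1}\int\Phi\,d\mu$. This disposes of all ergodic
measures of zero entropy.
\end{proof}

Until the end of Lemma \ref{lem:anti}, fix $(\omega,\iota)$ with $\omega$ as in
Lemma \ref{lem:entropy}, and write $T,g$ for $T_\omega,g^\iota$. Fix
$\rho<\rho_2<Q(T,g)$. The two suprema in that lemma are continuous, strictly
decreasing functions of the coefficient of the exponent, and they agree when it is
zero. So there are $p,q>0$ with $p+q=r$ for which both equal $\log Q$. Choose ergodic
measures $\mu_u,\mu_s$, with entropies $h_u,h_s>0$ and exponents
$\chi^u=\chi^u_{\mu_u}$, $\chi^s=\chi^s_{\mu_s}$, such that
\begin{equation}\label{eq:measures}
\tfrac12h_u+\int\Phi\,d\mu_u-q\chi^u>\log\rho_2,\qquad
\tfrac12h_s+\int\Phi\,d\mu_s-p\chi^s>\log\rho_2 .
\end{equation}
Put $\chi=\chi^u\chi^s/(\chi^u+\chi^s)$, $n_u=\lfloor n\chi/\chi^u\rfloor$ and
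$n_s=n-n_u$. Then $n_u\chi^u$ and $n_s\chi^s$ both equal $n\chi+\Or(1)$.

\begin{lem}\label{lem:orbits}
For every $\ve>0$ and all large $n$ there is a set $\XX\subset\Fix T^n$ of at least
$e^{n_uh_u+n_sh_s-\ve n}$ points, on distinct orbits, such that for $x\in\XX$ and
$x_t=T^tx$:
\begin{itemize}
\item[(a)] $\sum_{t<n}\Phi(x_t)\ge n_u\int\Phi\,d\mu_u+n_s\int\Phi\,d\mu_s-\ve n$;
\item[(b)] $|x_t-x_{t'}|\ge e^{-\ve n}$ for $0\le t<t'<n$;
\item[(c)] up to factors $e^{\pm\ve n}$, we have
$\|DT^{t-t'}|_{E^u(x_{t'})}\|=e^{-(t'-t)\chi^u}$ for $0\le t\le t'\le n_u$, and
$\|DT^{t'-t}|_{E^s(x_t)}\|=e^{-(t'-t)\chi^s}$ for $n_u\le t\le t'\le n$.
\end{itemize}
\end{lem}
\begin{proof}
Draw $(y,y')$ according to $\mu_u\times\mu_s$. By specification there is
$x\in\Fix T^n$ whose orbit follows $T^ty$ on $[0,n_u]$ and $T^ty'$ on $[n_u,n]$. The
error is exponentially small in the distance from $t$ to $\{0,n_u,n\}$. We show that
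(a), (b), (c) hold with probability tending to $1$. For (a) this is the ergodic
theorem.

Take $\ve_1\ll\ve_2\ll\ve$. By Oseledets' theorem, (c) holds with high probability
for the orbits of $y$ and $y'$, with $\ve_1$ in place of $\ve$. At distance more than
$\ve_2n$ from $\{0,n_u,n\}$, the one-step matrices along $x$ differ from those along
$y,y'$ by at most $e^{-c\ve_2n}$, since the bundles are H\"older. Expanding a product
in these differences gives a relative error of at most
\[
\sum_{i\ge1}(Cne^{-c\ve_2n})^ie^{(i+2)\ve_1n}=o(1).
\]
The remaining steps cost $e^{C\ve_2n}$. This gives (c).

Next recall the Brin--Katok theorem \cite{BK}. For an ergodic measure of entropy $h$,
the Bowen ball of length $l$ and small fixed radius about almost every point has
measure $e^{-hl+o(l)}$. We discard a set of small measure to make this uniform.

Suppose that (b) fails. Shift $t$ and $t'$ together by at most $c\ve n$. We can
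arrange that $t$ lies in a fixed grid of $\Or(1/\ve)$ times and that both are at
distance at least $c'\ve n$ from $\{0,n_u,n\}$. The corresponding points on the
orbits of $y,y'$ are then $e^{-\ve'n}$-close, for some fixed $\ve'>0$.

If these points lie on different orbits, the event has probability $o(1)$ by
independence. Indeed, a ball of radius $2e^{-\ve'n}$ is contained in a Bowen ball of
length proportional to $n$, and $h>0$. If they lie on the same orbit, invariance
reduces us to the events $|y-T^iy|<e^{-\ve'n}$ with $0<|i|\le n$. Say $i>0$. Then the
orbits of $y$ and $T^iy$ stay $e^{-\ve'n/2}$-close for a time $l$ proportional to $n$.
So two such points $y$ that are $\delta$-close up to time $i$ are $2\delta$-close up
to time $i+l$. The event is therefore covered by $e^{hi+o(n)}$ Bowen balls of measure
$e^{-h(i+l)+o(n)}$. Summing over $i$ proves (b).

Finally, the pairs $(y,y')$ that give the same $x$ lie in a product of Bowen balls of
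measure $e^{-n_uh_u-n_sh_s+o(n)}$. This gives the number of points.
\end{proof}

Given a polynomial $\Theta$ with $\Theta(0)=1$ and an integer $l\ge1$, let $b_n$ be the
coefficient of $z^n$ in $\Theta(z)^{\lfloor n/l\rfloor}\de(z)$. It is a function of
the random variables.

\begin{lem}\label{lem:anti}
There are $c>0$ and rational $\kappa,\kappa'>0$ such that the following holds for
large $n$. Put $j=\lfloor\kappa n\rfloor$ and $j'=\lfloor\kappa'n\rfloor$. If the
variables $\theta=(\omega_{j,a})_a$ and $(\iota_{j',a})_a$ are drawn afresh and all
others are kept, then $|b_n|\ge\rho^n$ with probability at least $c$.
\end{lem}
\begin{proof}
Fix a large integer $k$. Put $\kappa=C/k$, $\eta=2^{-j}$ and $\sigma=\eta^\nu$, where
the integer $C=C(T)$ is such that $\operatorname{Lip}(T)^{n/k+1}\le\eta^{-1/2}$. Take
$\ve\ll k^{-2}$, and choose $\kappa'$ with
\[
\sigma e^{-(\chi+3\ve)n}\le2^{-j'}\le\sigma e^{-(\chi+2\ve)n}.
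\]
Write $T_\theta$ for the new map and $x_t(\theta)$ for the continuation of a periodic
orbit. We have $|x_t(\theta)-x_t|\le C\sigma=o(\eta)$.

\emph{Step 1: labelling the orbits.} Expand the exponential that defines $\de$, and
group the terms by the set of periodic points they involve. This gives
$b_n=\sum_Yb_{n,Y}$, where $Y$ runs over the $T$-invariant sets with at most $n$
points. There are at most $C^n$ such sets. Each $b_{n,Y}$ is a polynomial of degree at
most $n$ in the values of the weight on the continuation of $Y$, and the moduli of its
coefficients sum to at most $C^n$. It depends on $\theta_a$ only for $a$ in
\[
\mathcal N(Y)=\{a\in\Z^D:\ a\in2^jY+[-3,3]^D\},\qquad\#\mathcal N(Y)\le Cn.
\]

For $x\in\XX$, let $O_x$ be its orbit. Let $S_x$ consist of a nearest lattice point to
each of the $k$ points $2^jx_{\lfloor in/k\rfloor}$, $0\le i<k$. We claim that
\begin{equation}\label{eq:label}
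S_x\subset\mathcal N(Y)\quad\Longrightarrow\quad Y=O_x .
\end{equation}
Indeed, by invariance $Y$ contains a point $y_t$ within $C\eta^{1/2}$ of each $x_t$. By
Lemma \ref{lem:orbits}(b) these $n$ points are distinct, so they exhaust $Y$ and
$Ty_t=y_{t+1}$. Expansivity gives the claim.

\emph{Step 2: each variable in $S_x$ moves $x_0$.} Let $a\in S_x$ correspond to
$x_{t-1}$, and vary only $v=v_{j,a}$. The variation of $x_0(\theta)$ is
$\G_\theta(0,t)\,\sigma D\pi\,\dot v$. Here $\G_\theta(i,t)$, $i,t\in\Z/n\Z$, is the
matrix of the inverse of
\[
(\xi_i)\longmapsto\big(\xi_i-DT_\theta(x_{i-1}(\theta))\xi_{i-1}\big),
\]
in charts centred at the $x_i$. For the original map, $\G(i,t)$ carries stable vectors
forward and unstable vectors backward from $t$ to $i$, summed over the turns around
the orbit. Put $m(t)=\min\{t\chi^u,(n-t)\chi^s\}\le\chi n$ for $0\le t\le n$. Lemma
\ref{lem:orbits}(c) gives
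\[
\|\G(i,t)\|\le Ce^{2\ve n+m(i)-m(t)},\qquad\|\G(0,t)\|\ge c\,e^{-\ve n-m(t)}.
\]
The coefficients of the operator change by $\Or(\eta^\alpha)$ with $\theta$. As
$\ve\ll\kappa$, the Neumann series gives
$\|\G_\theta(0,t)-\G(0,t)\|=o(\|\G(0,t)\|)$, uniformly in $\theta$. So in a fixed
direction of $v$, a fixed linear coordinate of $x_0(\theta)$ has derivative at least
$c\,\sigma e^{-(\chi+\ve)n}$. Therefore, for every point $x'$ and all values of the
other variables,
\begin{equation}\label{eq:move}
\mathbb P_v\big(|x_0(\theta)-x'|\le10D\,2^{-j'}\big)\le Ce^{-\ve n}.
\end{equation}

\emph{Step 3: a sparse set of variables.} There are an integer $K$, independent of
$n$, and a set $Z\subset\Z^D$ such that $\#(Z\cap\mathcal N(Y))\le K$ for all $Y$, and
such that
\[
\XX'=\{x\in\XX:\ Z\cap\mathcal N(O_x)=S_x\}
\quad\text{satisfies}\quad\#\XX'\ge\tfrac14e^{-k\ve n}\#\XX .
\]
To see this, put each $a$ in $Z$ independently with probability $e^{-\ve n}$. The
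expected value of $\#\XX'/\#\XX$ is at least $\frac12e^{-k\ve n}$. So the second
requirement holds with probability at least $\frac14e^{-k\ve n}$. The first fails with
probability at most $C^n(Cne^{-\ve n})^K$, which is smaller when $K$ is large.

We now draw $\theta$ as follows. For $a\notin Z$, draw $\theta_a$ once. For $a\in Z$,
draw two independent copies $\theta_a^\pm$, and select one with a uniform sign
$\varsigma_a$.\footnote{This is the usual decoupling device for anti-concentration of
polynomials; compare \cite{CTV}.} For $x\in\XX'$, the orbit $x_t(\theta^\varsigma)$
depends only on the signs in $S_x$. Call $x$ \emph{good} if
$|x_0(\theta^\varsigma)-x_0(\theta^+)|>10D\,2^{-j'}$ whenever these signs are not all
$+$. By \eqref{eq:move} and Markov's inequality, with probability at least $1/2$ at
least half of $\XX'$ is good. Fix such an outcome. Only the signs $\varsigma_a$ and
$\iota_{j',a}$ remain random.

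\emph{Step 4: a polynomial of bounded degree.} The signs $\iota_{j',a}$ enter the
weight with the exponentially small factor $e_n=j'^{-2}2^{-rj'}$. Expand $b_n$ in
powers of $e_n$. The terms of order greater than $K$ sum to at most $C^n(Cne_n)^K$.
After increasing $K$ this is at most $\rho^n$. What remains is a multilinear
polynomial $b_n^*$ of degree at most $2K$ in all the signs.

For a good $x$, take $a'$ nearest to $2^{j'}x_0(\theta^+)$, and consider the
coefficient of $\iota_{j',a'}\prod_{a\in S_x}\varsigma_a$ in $b_n^*$. By
\eqref{eq:label}, these monomials are distinct for distinct $x$, and only $Y=O_x$
contributes. The term $b_{n,O_x}$ is minus the product of the weights along the orbit,
divided by $|\det(\Id-DT_\theta^n)|$. By goodness and Lemma \ref{lem:orbits}(b),
$\iota_{j',a'}$ occurs in it only when all signs in $S_x$ are $+$. It then occurs
through the point $x_0$, where $\beta_{j',a'}=1$, and no sign $\iota_{j',a}$ occurs in
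two factors. Since the weight has no zeros, the coefficient has modulus
\[
2^{-k}e_n\exp\Big(\sum_{t<n}\Phi(x_t)+o(n)\Big).
\]
Now $r\chi n=qn_u\chi^u+pn_s\chi^s+\Or(1)$. So Parseval's identity, Lemma
\ref{lem:orbits} and \eqref{eq:measures} give
\[
\|b_n^*\|_{L^2}\ge\rho_2^n\,\sigma^re^{-Ck\ve n}\ge4\rho^n,
\]
provided $k$ is large and $\ve$ is small.

Bonami's inequality \cite{Bo} says that a polynomial of degree at most $2K$ in
independent uniform signs satisfies $\|b_n^*\|_{L^4}\le C_K\|b_n^*\|_{L^2}$. By the
Paley--Zygmund inequality, $|b_n^*|\ge2\rho^n$ with probability bounded below in terms
of $K$.
\end{proof}

We can now conclude. Fix $\Theta$, $l$, $\rho$ and $n_0$. Let $\mathcal A$ be the set
of $(\omega,\iota)$ for which $Q(T_\omega,g^\iota)>\rho$ and $|b_n|<\rho^n$ for all
$n\ge n_0$. For rational $\kappa,\kappa'>0$, the average of $1_{\mathcal A}$ over the
variables of levels $\lfloor\kappa n\rfloor$ and $\lfloor\kappa'n\rfloor$ tends to
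$1_{\mathcal A}$ in $L^1$. This follows by approximating $\mathcal A$ by cylinder sets.
So at almost every point of $\mathcal A$ these averages have upper limit $1$, for all
$\kappa,\kappa'$ at once. By Lemma \ref{lem:anti}, $\mathcal A$ is a null set. We
discard these sets for all $l$, $n_0$, all rational $\rho$, and all $\Theta$ with
coefficients in $\mathbb Q(i)$.

By Theorem \ref{th:1} and Fubini's theorem, $\de=\de_{T_\omega,g^\iota}$ is almost
surely holomorphic for $|z|<1/Q$. Suppose that it extends holomorphically to a disk
centred at a point of the circle $|z|=1/Q$. Remove from the circle a short open arc
around this point. By Runge's theorem there is $\Theta$ as above with $|\Theta|<1$ on
the remaining arc. Close this arc by a path inside the new disk and outside the circle.
For large $l$ we have $|\Theta(z)|<|Qz|^l$ on the whole contour. After shrinking the
contour slightly, it lies in the domain of $\de$ and satisfies
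$|\Theta(z)|\le|\rho'z|^l$ for some $\rho'<Q$. Cauchy's formula gives
$b_n=\Or(\rho'^{\,n})$. So $(\omega,\iota)$ lies in one of the discarded sets, and
Theorem \ref{th:2} is proved.\qed

\medskip
We do not know whether Theorem \ref{th:2} holds for weights with zeros. We end by
showing that the null set in Theorem \ref{th:1} is needed.

\begin{rem}\label{rem:last}
Let $T=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ on $\R^2/\Z^2$, with
eigenvalues $\lambda^{\pm1}$. Put $k_m=(T^m-T^{-m})(1,0)$ and
$u=\sum_{m\ge1} m^{-2}\lambda^{rm}e^{2\pi ik_m\cdot x}\in\Co^r$. The mean $\bar u_n$ of
$u$ over $\Fix T^n$ tends to $0$, and $\bar u_{2m}\ge m^{-2}\lambda^{rm}$. Hence
\[
\partial_t\de_{T,1+tu}(z)\big|_{t=0}=-(1-z)\sum_{n\ge1}\bar u_nz^n
\]
has radius of convergence at most $\lambda^{-r/2}$. By Hartogs' lemma, the functions
$\de_{T,1+tu}$, for all small complex $t$, cannot be holomorphic in a common larger disk.
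But $Q_{1/2}(T,1+tu)^{-1}\to\lambda^{-(r+1)/2}$ as $t\to0$. So for suitable $g=1+tu$ the
conclusion of Theorem \ref{th:1} fails at $\omega=0$.
\end{rem}

\end{document}
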